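\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\tr}{\mathsf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
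\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Picard--Lefschetz formulas and conifold monodromy]{Picard--Lefschetz formulas for toric Calabi--Yau orbifolds and Kontsevich's conifold monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mirror of a toric Calabi--Yau orbifold is a family of affine hypersurfaces, which for threefolds are punctured Riemann surfaces. We prove the conjecture of Aspinwall--Plesser--Wang that the monodromy of the derived category around each component of the discriminant is the twist by a spherical functor from the corresponding Higgs phase. As an application, we prove Kontsevich's conjecture that the conifold monodromy is the twist by the structure sheaf, for Calabi--Yau complete intersections given by irreducible nef-partitions, in every dimension and Picard rank.
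\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mirror symmetry takes place in families. The smooth members of a family of algebraic varieties look alike to symplectic geometry, so a loop in the parameter space should act on the derived category of the mirror. If the loop encircles a nodal member, its symplectic monodromy is a Dehn twist. One therefore expects the derived category to obey a Picard--Lefschetz formula as well.

Punctured Riemann surfaces give the first interesting case. Hong, Jin and Lee \cite{HJL} prove closed-string mirror symmetry for abelian covers of the pair-of-pants, with a mirror living on an orbifold $[\C^3/\hat G]$, and compare it in examples with a second mirror on a toric resolution. The two mirrors are limits of one family of surfaces. Between the limits the surface can degenerate, either by acquiring a node or by a collision of punctures. We determine what such degenerations do to the mirror, in all dimensions.

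Let $Y$ be a semiprojective toric Calabi--Yau orbifold, given by a triangulation of a lattice polytope $\Delta$. Its mirror family consists of Laurent polynomials $f_c=\sum c_iy^{a_i}$ with Newton polytope $\Delta$. Each irreducible component $\nabla_\gamma$ of the discriminant belongs to a face $\gamma$ of $\Delta$, and records that the part of $f_c$ on this face has a critical point. Two predictions describe the monodromy.
\begin{itemize}
\item Kontsevich conjectured that, for a Calabi--Yau complete intersection $X$ in a toric variety, the principal component $\nabla_\Delta$ gives the twist by $\cO_X$. See \cite{Ho1,AHK}.
\item Extending ideas of Horja \cite{Ho2}, Aspinwall--Plesser--Wang \cite{APW} attached a toric stack $Z_\gamma$, the \emph{Higgs phase}, to each component. They conjectured that $\nabla_\gamma$ gives the twist by a spherical functor $D^b(Z_\gamma)\to D^b(Y)$. We follow the formulation of Kite--Segal \cite[\S1.4]{KiS}.
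\end{itemize}
We prove both. The difficulty is that variation of GIT only sees loops near the walls of the secondary fan. Such a loop usually encloses several branches of several components, and there need not be a wall at which a given component appears alone. Our key idea is to \emph{create} one by adding monomials to $f_c$. The argument has four steps.

\begin{enumerate}
\item[\bf (a)] {\bf A model for the monodromy.}
The conjectures presuppose an action of loops, and we set one up in a form suited to computation. Using the algebraic moment map, we regard $f_c$ as a homogeneous function $W$ on a cotangent bundle, and take the sheaves on whose microsupport $W$ is real and positive. The resulting parallel transport is the expected B-brane monodromy: large radius loops act by line bundles, and walls by window equivalences (Corollary \ref{cor:windows}).

\item[\bf (b)] {\bf Line bundles away from the large radius limits.}
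Every toric line bundle defines an object for every $c$. This object is parallel as long as an explicit least squares error stays below $1/4$ (Proposition \ref{prop:grade}). At a wall this recovers the grade restriction rule of \cite{HHP}. It also applies along real paths that lead to the conifold point.

\item[\bf (c)] {\bf Moving a node to a wall.}
We enlarge the face $\gamma$ inside its own affine span by a copy of the configuration of a local projective space. This does not change $Z_\gamma$. The enlarged component is irreducible, so all its meridians are conjugate. One of them comes from $\nabla_\gamma$, and another sits alone at a wall. We then show that the spherical functor of this wall, once transported, is supported on the original $Y$.

\item[\bf (d)] {\bf The vanishing object.}
For a complete intersection we use (b) to follow a Koszul complex to the conifold point. It becomes acyclic on the other side, and this identifies the spherical object found in (c).
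\end{enumerate}

Meridians are oriented clockwise throughout, and $T_F$ denotes the twist by $F$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:introA}
Let $Y$ be a semiprojective toric Calabi--Yau orbifold, and let $\nabla_\gamma$ be a component of its discriminant. The monodromy of every meridian of $\nabla_\gamma$ is the twist by a spherical functor
\[F:D^b(Z_\gamma)\longrightarrow D^b(Y).\]
For every graded superpotential $w$ on $Y$, its action on the category of matrix factorizations is the twist by an induced spherical functor $\MF(Z_\gamma,w)\to\MF(Y,w)$.
\end{thm}

\begin{thm}[Corollary \ref{cor:kontsevich}]\label{thm:introB}
Let $P$ be a projective toric orbifold whose rays generate the lattice, and let $X\subset P$ be a Calabi--Yau complete intersection given by an irreducible nef-partition. Then the meridian at the positive real conifold point acts on $D^b(X)$ by $T_{\cO_X}$. Hence every meridian of the principal component acts by a conjugate of $T_{\cO_X}$.
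\end{thm}

Irreducibility, recalled in \ref{subsec:ci}, is automatic for hypersurfaces. It excludes products, whose structure sheaves are not spherical.

These statements were known in Picard rank one, where the discriminant is a single point \cite{HHP,Se,HLSh}; see also \cite{CIR}. For quasi-symmetric weights the discriminant is an arrangement of translated subtori. In that case the monodromy was constructed in \cite{HLSa} and extended to a perverse schober by \v Spenko and Van den Bergh (see \cite{SV1}). Further examples appear in \cite{DS,Ki,BHH,LR}. For general weights, Horja \cite{Ho1} proved cases of Kontsevich's conjecture at the level of periods, and \cite{SV2} constructs an action on the derived category of the toric boundary. Kite and Segal \cite{KiS} extracted from the Aspinwall--Plesser--Wang conjecture an equality of multiplicities, which was proved in \cite{HK,HZ}. Theorem \ref{thm:introA} establishes the categorical conjecture which motivated that equality, and does not use it.

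The model in (a) builds on the coherent-constructible correspondence \cite{Bo,FLTZ,Kuw}, on its interpretation by Gammage--Shende \cite{GS}, and on the deformation and wrapping techniques of Zhou \cite{Zh1} and Kuo \cite{Kuo}. We do not compare it with a Floer-theoretic Fukaya category, and no such comparison is used. We also leave open the structure along strata of the discriminant of higher codimension.

\section{Preliminaries}

We work over $\C$ with stable $\infty$-categories. All functors and fiber products are derived. We write $\ee(x)=\exp(2\pi\ii x)$, and $e_i$ for the standard basis of $\Z^n$.

\subsection{Toric Calabi--Yau phases}\label{subsec:phases}
Let $M$ be a lattice with dual $N$, and put $V=M_\R$. A \emph{configuration} is a family $A=(a_1,\dots,a_n)$ in $N$ which spans $V^*$, such that some $\one\in M$ has $a_i(\one)=1$ for all $i$. Repetitions are allowed. We embed $V$ in $\R^n$ by $u_i=a_i(u)$, and order $\R^n$ coordinatewise. Put
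\[\rho(\xi)=\xi(\one),\qquad C=\textstyle\sum_i\R_{\ge0}a_i,\qquad \Delta=C\cap\{\rho=1\}.\]
A \emph{relation} is a vector $z\in\C^n$ with $\sum z_ia_i=0$. For a set of indices $\tau$, let $\Delta_\tau$, $C_\tau$ and $N_\tau$ be the convex hull, the cone and the lattice generated by the $a_i$ with $i\in\tau$.

A \emph{cell} of a height vector $\nu\in\R^n$ is a set $\{i:u_i=\nu_i\}$, where $u\in V$ and $u\le\nu$. The cells give a polyhedral subdivision of $\Delta$. Every relation supported on a cell is orthogonal to $\nu$. The nonempty cells of $\nu=0$ are the \emph{faces}. We call $\nu$ \emph{generic} if all its cells are linearly independent. The generic heights form open convex cones, called chambers.

Let $G=\Hom(\Z^n/M,\Gm)\subset\Gm^n$ and $\T=\Gm^n/G$. Let $U_\nu\subset\mathbb A^n$ consist of the points whose vanishing coordinates lie in one cell. For generic $\nu$, the stack $Y=[U_\nu/G]$ is a \emph{phase}. These are the toric Calabi--Yau orbifolds of Theorem \ref{thm:introA}. Every phase maps to $\Spec R$, where $R=\C[M\cap\Z_{\ge0}^n]$.

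We write $\sD(Y)$ for the derived category of $\T$-equivariant quasi-coherent sheaves. It is generated by the line bundles $\cO(m)$, $m\in\Z^n$, and there is a monomial map $\cO(m)\to\cO(m')$ for $m\le m'$. A functor is \emph{linear}, or $R$-linear, if it preserves colimits and is linear over $\sD(\Spec R)$. The latter category is generated by invertible objects, so colimit-preserving adjoints of linear functors are linear. A linear functor which preserves perfect complexes induces, by base change, a functor of the ordinary categories $D^b$.

\begin{lemma}\label{lem:rigid}
If two linear autoequivalences of $\sD(Y)$ are isomorphic as $\sD(\mathrm{pt})$-linear functors, then they are isomorphic as linear functors.
\end{lemma}

\begin{proof}
We may assume that one of them is the identity. By \cite[Theorem 1.2]{BFN}, linear functors are equivariant kernels on $Y\times_RY$, and forgetting linearity is pushforward to $Y\times Y$. This pushforward is $t$-exact, conservative, and fully faithful on hearts. The kernel of the identity lies in the heart, so it is determined by its pushforward.
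\end{proof}

\subsection{The discriminant and the Higgs phases}\label{subsec:disc}
For $c\in(\C^*)^n$ put $f_{c,\tau}(y)=\sum_{i\in\tau}c_iy^{a_i}$, where $y\in\Hom(N,\C^*)$. A point $y$ is critical exactly when the vector with entries $c_iy^{a_i}$ on $\tau$, and $0$ elsewhere, is a relation. We then call it a \emph{critical vector}.

For a face $\gamma$, let $\nabla_\gamma$ be the closure of the set of $c$ for which $f_{c,\gamma}$ has a critical point. It is irreducible. The \emph{discriminant} is $\nabla=\bigcup_\gamma\nabla_\gamma$, and $\cU=(\C^*)^n\setminus\nabla$. By a \emph{component} we mean a $\nabla_\gamma$ which is a hypersurface. The principal one, for the full face, is denoted $\nabla_\Delta$.

Projective biduality \cite[Chapter 1]{GKZ} gives the following facts about a general point $c$ of a component $\nabla_\gamma$. It lies on no other $\nabla_\beta$. The hypersurface $\{f_{c,\gamma}=0\}$ in $\Hom(N_\gamma,\C^*)/\C^*$ has exactly one singular point, which is a node. A disc $c(s)$ through $c$ is transverse to $\nabla_\gamma$ if and only if $\partial_sf_{c(s),\gamma}\neq0$ at the node. A \emph{meridian} is the boundary of a small disc transverse to $\nabla$ at a smooth point, joined to a base point by any path. All meridians of one component are conjugate.

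The integral relations supported on $\gamma$ generate a subtorus $G_\gamma\subset G$. The \emph{Higgs problem} is the action of $G/G_\gamma$ on $\mathbb A^{\gamma^c}$. Its cells, chambers and semistable loci $U^\gamma_\nu$ are defined as in \ref{subsec:phases}, using $\nu\in\R^{\gamma^c}$, the space $\gamma^\perp\subset V$, and the images $\bar a_j$ of the $a_j$ in $(\gamma^\perp)^*$. Choose a chamber whose closure contains $(-1,\dots,-1)$, and call it \emph{minimal}. Its quotient is the \emph{Higgs phase} $Z_\gamma$ \cite[\S3]{KiS}. Thus
\begin{equation}\label{eq:higgs}
[Z_\gamma/\T]=\big[\,U^\gamma_\nu\,/\,(N_\gamma\otimes\Gm)\times\Gm^{\gamma^c}\big],
\end{equation}
where $N_\gamma\otimes\Gm$ acts trivially. Our results hold for every choice of minimal chamber.

The ring $R_\gamma=\C[M\cap\Z^n_{\ge0}\cap\gamma^\perp]$ is both a subring and a quotient of $R$, and there are maps $Z_\gamma\to\Spec R_\gamma\subset\Spec R$. If the $a_i$ generate $N$, then $Z_\Delta$ is a point.

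\subsection{Spherical functors and superpotentials}\label{subsec:mf}
Let $F$ be a functor with adjoints $F^L$ and $F^R$. Its twist is $T_F=\mathrm{cone}(FF^R\to\id)$. It is \emph{spherical} if both $T_F$ and $\mathrm{cone}(\id\to F^RF)$ are equivalences \cite{AL}. The left adjoint of $T_F$ is $\mathrm{fib}(\id\to FF^L)$. For linear spherical functors we also require that $F$, $F^L$ and $F^R$ preserve perfect complexes.

A \emph{graded superpotential} is an element $w\in R$ of weight one for a cocharacter $\Gm\to\T$. Let $Y_0\subset Y$ be its derived zero locus, and put
\[\MF(Y,w)=D^b([Y_0/\Gm])/\mathrm{Perf}.\]
Define $\MF(Z_\gamma,w)$ likewise. The base change of a linear functor to the zero loci commutes with pushforward and pullback along their inclusions. So if the functor preserves perfect complexes, its base change preserves both coherent and perfect complexes, and descends to $\MF$. This construction respects adjunctions and cones. In particular it takes linear spherical functors to spherical functors, and twists to twists.

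\subsection{Microlocal sheaves}\label{subsec:sheaves}
We use unbounded complexes of sheaves on $V$, with the conventions of \cite{KS}; see \cite{RS,GV,Kuo} for the unbounded setting. Points of $T^*V$ are written $(\theta,\xi)$. Let $\ms(\cF)$ be the closure of the image of the microsupport of $\cF$ in the cosphere bundle of $V/M$. Let $\cD$ be the category of sheaves with microsupport in $V\times C$. For $\cF\in\cD$, the set $\ms(\cF)$ is a compact subset of
\[S=(V/M)\times\Delta .\]
We use two standard facts.
\begin{enumerate}
\item[(S1)] The sheaves with microsupport in a given closed conic set are closed under limits and colimits, and their inclusion has a left adjoint \cite{GV,Kuo}.
\item[(S2)] Let $C'\subset V^*$ be a closed convex cone. The sheaves with microsupport in $V\times C'$ are those pulled back from the topology whose open sets satisfy $O=O-C'^\vee$. For such a sheaf, a convex open set $O$ and $O-C'^\vee$ have the same sections \cite[\S3.5, Proposition 5.2.3]{KS}.
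\end{enumerate}

By (S2), the ordered group $V$ acts on $\cD$ by translations $\tr_u$, with morphisms $\tr_u\to\tr_{u'}$ for $u\le u'$. We abbreviate $\tr_{s\one}$ to $\tr_s$. The category $\sD(\Spec R)$ is the category of presheaves on the ordered group $M$, so it acts on $\cD$, with $R(m)$ acting by $\tr_m$. A diagram indexed by an $M$-invariant subposet of $\Z^n$ is called \emph{equivariant} if it is compatible with this action of the ordered group $M$.

Our Hamiltonian flows are $\dot\theta=\partial_\xi H$, $\dot\xi=-\partial_\theta H$. The flow of $\rho$ is $\tr_s$. The following is a standard form of noncharacteristic deformation; compare \cite{Zh1,Kuo}.

\begin{lemma}\label{lem:gks}
Let $H$ be a smooth $M$-periodic function on $T^*V\setminus0$, homogeneous of degree one, with flow $\varphi_s$. Suppose that $H\ge0$ on $\ms(\cF)$. Then there are sheaves $\cF_s$ with $\cF_0=\cF$ and $\ms(\cF_s)=\varphi_s(\ms(\cF))$, and maps $\cF\to\cF_s$ for $s\ge0$. If $\ms(\cG)$ is disjoint from $\ms(\cF_t)$ for $0\le t<s$, then $\Hom(\cF_s,\cG)\to\Hom(\cF,\cG)$ is an isomorphism.
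\end{lemma}

\begin{proof}
By \cite[Theorem 3.7, Proposition 4.8]{GKS}, the $\cF_s$ are the slices of a sheaf $\tilde\cF$ on $V\times\R$. The fiber of $\cF\to\cF_s$ is the proper pushforward of $\tilde\cF_{V\times[0,s)}$ to $V$. Let $p$ denote the quotient by $M$, and let $q:(V/M)\times\R\to V/M$ be the projection. Let $\mathcal H$ be the pushforward of $\mathcal Hom(p_!\tilde\cF,q^!p_*\cG)$ to $\R$. Every nonzero covector in the microsupport of $\tilde\cF$ has $\xi\ne0$. Hence \cite[Propositions 5.4.4 and 5.4.14]{KS} show that $\mathcal H$ is locally constant on some interval $(-\epsilon,s)$. Up to shift, the cone of our map is a direct factor of $\Hom(\C_{[0,s)},\mathcal H)=0$.
\end{proof}

\section{A sheaf model for the mirror family}

In this section we set up the monodromy and prove the two properties on which Section \ref{sec:PL} rests, Propositions \ref{prop:grade} and \ref{prop:local}.

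\subsection{Admissible functions and parallel transport}
We identify functions on $S$ with periodic functions on $V\times C$ which are homogeneous of degree one in $\xi$.

\begin{defn}\label{def:adm}
Let $\kappa>0$. A function $W:S\to\C$ is \emph{$\kappa$-admissible} if it is a uniform limit of restrictions of smooth periodic homogeneous functions $W'$ on $T^*V\setminus0$ such that
\begin{enumerate}
\item[(i)] $W'(\theta+s\one,\xi)=\ee(s)W'(\theta,\xi)$;
\item[(ii)] $\partial_\theta W'(\theta,\xi)$ lies in the complex span of every facet of $C$ containing $\xi$;
\item[(iii)] $\im(\overline{\partial_\xi W'}\cdot\partial_\theta W')\ge2\pi\kappa^2$ on $S$.
\end{enumerate}
We put $\cC(W)=\{\cF\in\cD: W(\ms(\cF))\subset\R_{>0}\}$. A sheaf $\cF\in\cD$ is \emph{$W$-negative} if $\im W<0$ on $\ms(\cF)$.
\end{defn}

\begin{lemma}\label{lem:wrap}
Let $W$ be $\kappa$-admissible and let $\cF$ be $W$-negative. There is a map $\cF\to\cF_\infty$ in $\cD$ with $W(\ms(\cF_\infty))\subset[\kappa,\infty)$, which induces an isomorphism on $\Hom(-,\cG)$ for every sheaf $\cG$ on $V$ such that $\ms(\cG)$ misses $\{\im W<0\}\subset S$.
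\end{lemma}

\begin{proof}
Choose $\delta\in(0,\kappa)$ with $\im W\le-2\delta$ on $\ms(\cF)$. Choose a small $\alpha>0$, then $W'$ as in Definition \ref{def:adm} with $|W'-W|<\delta\sin\alpha$, and write $e^{\ii\alpha}W'=g+\ii h$. If $\alpha$ is small enough, then $h\le-\delta$ and $-\pi+\alpha\le\arg W'\le-\alpha$ on $\ms(\cF)$. The flow of $-h$ preserves $V\times C$ by (ii). By (i) and (iii) it satisfies
\[\dot h=0,\qquad \dot g\ge2\pi\kappa^2\rho,\qquad \dot\rho=2\pi g .\]

Consider a trajectory starting in $\ms(\cF)$. While $g\le0$, the ratio $|h|/\rho$ does not decrease. Once $g\ge0$, the function $g^2+h^2-\delta^2\rho^2$ does not decrease. So $|W'|\ge\delta\rho$ for all time. Also $\arg W'$ increases and stays below $-\alpha$. Thus $\im W'\le-\rho\delta\sin\alpha$, and the trajectory stays in $\{\im W<0\}$.

Since $\rho\ge|h|/\max_S|W'|$, the function $g$ tends to $+\infty$, uniformly in the starting point. So does $\rho$, and $h/\rho\to0$. The ratio $x=g/\rho$ is eventually positive and satisfies $\dot x\ge2\pi(\kappa^2-x^2)$, so $\liminf x\ge\kappa$ uniformly.

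Taking $\alpha$ small and the time large, Lemma \ref{lem:gks} gives a map from $\cF$ to a $W$-negative sheaf on whose microsupport $W$ is as close to $[\kappa,\infty)$ as we wish. This map is an isomorphism on $\Hom(-,\cG)$. Repeat the construction with errors tending to zero, and let $\cF_\infty$ be the colimit. Its microsupport is as claimed, by (S1) applied to each tail of the sequence.
\end{proof}

Let $\cF\in\cC(W)$ and $0<s<1/2$. By Lemma \ref{lem:gks}, the map $\tr_{-s}\cF\to\cF$ is universal among maps to $\cC(W)$. So $\cF\cong(\tr_{-s}\cF)_\infty$, and $\cC(W)$ is defined by the closed condition $W(\ms(\cF))\subset[\kappa,\infty)$. By (S1) its inclusion in $\cD$ has a linear left adjoint $L_W$. For $W$-negative $\cF$ we have $L_W\cF=\cF_\infty$.

For $\kappa$-admissible $W,W'$ with $|W-W'|<\kappa/10$, define
\[\Phi_{W'W}=L_{W'}\circ\tr_{-1/8}:\cC(W)\to\cC(W').\]

\begin{prop}\label{prop:transport}
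If $\cP$ is both $W$-negative and $W'$-negative, then the natural maps
\[\Phi_{W'W}L_W\cP\longleftarrow L_{W'}\tr_{-1/8}\cP\longrightarrow L_{W'}\cP\]
are isomorphisms. Moreover $\Phi_{WW}\cong\id$ and $\Phi_{W''W'}\Phi_{W'W}\cong\Phi_{W''W}$ as linear functors, whenever these are defined.
\end{prop}

\begin{proof}
Let $\cG\in\cC(W')$. Then $\im W>0$ on $\ms(\tr_{1/8}\cG)$, so Lemma \ref{lem:wrap} gives $\Hom(L_W\cP,\tr_{1/8}\cG)=\Hom(\cP,\tr_{1/8}\cG)$. This treats the first map. For $0\le s\le1/8$, the set $W'(\ms(\tr_{-s}\cP))$ misses $\R_{>0}$, so Lemma \ref{lem:gks} treats the second. We have already seen that $\Phi_{WW}\cong\id$. For the last claim apply the first one to $W'$, $W''$ and $\cP=\tr_{-1/8}\cF$, where $\cF\in\cC(W)$.
\end{proof}

Subdividing a continuous path of $\kappa$-admissible functions now gives a linear equivalence, its \emph{parallel transport}. Up to isomorphism it is independent of the subdivision and invariant under homotopy.

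\subsection{Laurent polynomials as admissible functions}\label{subsec:potentials}
For $c\in(\C^*)^n$ and $\xi\in C$, let $r_c(\xi)$ be the point which minimizes $\sum r_i\log(r_i/|c_i|)$ on the polytope $\{r\in\R^n_{\ge0}:\sum r_ia_i=\xi\}$. It is continuous in $(c,\xi)$ and homogeneous in $\xi$. This is the classical inverse of the algebraic moment map. If $\xi$ lies in the relative interior of $C_\beta$ for a face $\beta$, then $r_c(\xi)$ is the unique point of the polytope with support $\beta$ and $r_i=|c_i|e^{u_i}$ on $\beta$ for some $u\in V$. In the interior of $C$ it is smooth, and
\begin{equation}\label{eq:dr}
dr_i=r_i\,a_i\circ Q^{-1},\qquad Q=\textstyle\sum_jr_j\,a_j\otimes a_j:V\to V^*.
\end{equation}

The next lemma is essentially known; see \cite{St} for (i) and \cite{GSZ} for (ii).

\begin{lemma}\label{lem:degen}
\begin{enumerate}
\item[(i)] The maps $r_c$ are Lipschitz with a constant independent of $c$.
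\item[(ii)] Let $\mu\in\R^n$. As $\lambda\to\infty$, the maps $r_{ce^{-\lambda\mu}}$ converge to a map $r_{c,\mu}$, uniformly on $\Delta$ and locally uniformly in $c$. For each cell $\tau$ of $\mu$, the restriction of $r_{c,\mu}$ to $\Delta_\tau$ is $r_{c|\tau}$ extended by zero.
\end{enumerate}
\end{lemma}

\begin{proof}
By Cramer's rule and the Cauchy--Binet formula, \eqref{eq:dr} is a convex combination of the finitely many maps $V^*\to\R^n$ which expand a vector in a basis chosen from $A$. This proves (i). In (ii) we minimize $\sum r_i\log(r_i/|c_i|)+\lambda\,\mu\cdot r$. Any limit of minimizers minimizes $\mu\cdot r$, and minimizes the first sum among such points. For $\xi\in\Delta_\tau$, the minimizers of $\mu\cdot r$ are the points supported on $\tau$. This gives pointwise convergence, also when $c$ varies in a convergent sequence, and (i) makes it uniform.
\end{proof}

Let $r$ be a uniform limit of maps $r_c$ on $\Delta$, and let $\phi\in(\R/\Z)^n$. Put
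\[W_{r,\phi}=\sum_ir_i(\xi)\,\ee(\theta_i+\phi_i),\qquad v_{r,\phi}=\sum_ir_i(\xi)\,\ee(\theta_i+\phi_i)\,a_i .\]
Let $\widehat\cU$ be the space of pairs $(r,\phi)$ for which $v_{r,\phi}$ has no zero on $S$. Write $c_i=|c_i|\ee(\phi_i)$. Then $W_{r_c,\phi}$ is $f_c$ written in moment coordinates. The pair $(r_{c,\mu},\phi)$ lies in $\widehat\cU$ exactly when no $f_{c,\tau}$, for $\tau$ a nonempty cell of $\mu$, has a critical point. In particular $\cU$ maps to $\widehat\cU$.

For generic $\nu$, the map $r_\nu=r_{c,\nu}$ is independent of $c$ and gives the barycentric coordinates of the triangulation. The points $(r_\nu,\phi)\in\widehat\cU$ are the \emph{large radius limits} of the corresponding phase. They are joined to $\cU$ by the rays $ce^{-\lambda\nu}$, and serve as our base points.

\begin{lemma}\label{lem:adm}
Fix a Euclidean norm on $V^*$ with $|a_i|\le1$. If $|v_{r,\phi}|\ge2\kappa$ on $S$, then $W_{r,\phi}$ is $\kappa$-admissible.
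\end{lemma}

The proof is a calculation, given in Appendix \ref{app:adm}. It follows that parallel transport is defined along all paths in $\widehat\cU$ and is homotopy invariant.

\subsection{Line bundles and the grade restriction rule}
For a continuous function $\psi$ on $\Delta$, extended homogeneously, let $\cP_\psi\in\cD$ be the pushforward to $V$ of the constant sheaf on the open set
\[\{(\theta,\xi)\in V\times\Delta:\xi(\theta)<\psi(\xi)\},\]
extended by zero. Inclusions give maps $\cP_\psi\to\cP_{\psi'}$ for $\psi\le\psi'$. We have $\tr_u\cP_\psi=\cP_{\psi+u}$, compatibly with the maps $\tr_u\to\tr_{u'}$. For piecewise linear $\psi$ these are the twisted polytope sheaves of \cite{FLTZ,Zh2}.

Given $r$, a lift $\phi\in\R^n$, and $m\in\Z^n$, put
\begin{equation}\label{eq:sigma}
\psi_m=\sum_ir_i\,(m_i-\phi_i+\tfrac34),\qquad
\sigma(m)^2=\max_{\xi\in\Delta}\ \min_{u\in V}\ \sum_ir_i(\xi)\,(m_i-\phi_i-u_i)^2 .
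\end{equation}
The inner minimum is upper semicontinuous in all variables. So the maximum exists, and $\sigma(m)$ is upper semicontinuous in $(r,\phi)$. For $(r,\phi)\in\widehat\cU$ and $W=W_{r,\phi}$ we define the equivariant diagram
\[\cL(m)=L_W\cP_{\psi_m}\in\cC(W),\qquad m\in\Z^n .\]

\begin{lemma}\label{lem:negative}
We have $\im W\le-4\pi\big(\frac1{16}-\sigma(m)^2\big)$ on $\ms(\cP_{\psi_m})$.
\end{lemma}

\begin{proof}
Suppose first that $\psi$ is smooth near $\Delta$, and that $(\theta,\xi)$ lies in the microsupport of $\cP_\psi$, with $\xi\in\Delta$. By \cite[Propositions 5.4.4 and 5.4.14]{KS} and Euler's identity, $\theta-d\psi(\xi)$ is annihilated by the smallest face containing $\xi$. The vector $r(\xi)$ is supported on this face. Hence $W(\theta,\xi)=W(d\psi(\xi),\xi)$.

Next let $r=r_c$, and let $\xi$ be an interior point of $\Delta$. By \eqref{eq:dr}, $d\psi_m(\xi)=u+\frac34\one$, where $u$ attains the inner minimum in \eqref{eq:sigma}. Put $\epsilon=m-\phi-u$. The inequality $\cos x\ge\pi/4-x^2/\pi$, valid for all real $x$, gives
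\[\im W(d\psi_m(\xi),\xi)=-\sum_ir_i\cos(2\pi\epsilon_i)\le-4\pi\big(\tfrac1{16}-\sigma(m)^2\big).\]

In general choose $r_{c_k}\to r$, with associated functions $\psi_m^k$, and an interior point $\xi_0$ of $\Delta$. After passing to a subsequence, there are positive $\eta_k,\delta_k\to0$ such that the smooth functions $\psi^k_m(\xi+\eta_k\rho(\xi)\xi_0)-\delta_k\rho(\xi)$ increase to $\psi_m$. The colimit of their sheaves is $\cP_{\psi_m}$. By Lemma \ref{lem:degen}(i) and the two preceding paragraphs, these sheaves satisfy the estimate up to errors tending to zero. We conclude by (S1).
\end{proof}

\begin{prop}\label{prop:grade}
Consider a path in $\widehat\cU$ with a continuous lift of $\phi$, and a subposet $\cW\subset\Z^n$. Suppose that along the path the $\psi_m$, $m\in\cW$, vary equicontinuously and satisfy $\sigma(m)\le\sigma_0<1/4$. Then parallel transport takes the diagram $\cL|_\cW$ at the initial point to the diagram $\cL|_\cW$ at the endpoint. If $\cW$ is $M$-invariant, it does so equivariantly.
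\end{prop}

\begin{proof}
Fix a small $\epsilon>0$, and take two nearby points of the path, with data $W,\psi=\psi_m$ and $W',\psi'=\psi'_m$. By Lemma \ref{lem:negative} we may assume, for all $m\in\cW$ at once, that $|\psi-\psi'|\le\epsilon$, and that $\tr_s\cP_\psi$ and $\tr_s\cP_{\psi'}$ are negative for $W$ and $W'$ when $|s|\le2\epsilon$. In the chain
\[\cP_{\psi-\epsilon}\to\cP_{\psi'}\to\cP_{\psi+\epsilon}\to\cP_{\psi'+2\epsilon},\]
the functor $L_{W'}$ inverts both composites of two consecutive maps, by Lemma \ref{lem:gks}. So it inverts all three maps. Together with Proposition \ref{prop:transport} this gives
\[\Phi_{W'W}L_W\cP_\psi\cong L_{W'}\cP_\psi\cong L_{W'}\cP_{\psi-\epsilon}\cong L_{W'}\cP_{\psi'}.\]
All the maps used are natural in $m$ and equivariant.
\end{proof}

\subsection{Large radius limits and restriction to cells}
The following is the coherent-constructible correspondence \cite{Bo,FLTZ,Kuw} in our setting. Since we need it equivariantly and for every $\phi$, a proof is included in Appendix \ref{app:ccc}.

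\begin{prop}\label{prop:ccc}
At a large radius limit of a phase $Y$, with a lift $\phi\in\R^n$, there is a linear equivalence $B:\sD(Y)\to\cC(W)$ taking the equivariant diagram $\cO(m)$ to $\cL(m)$.
\end{prop}

Through $B$, every loop based at a large radius limit of $Y$ gives a linear autoequivalence of $\sD(Y)$, and hence autoequivalences of $D^b(Y)$ and $\MF(Y,w)$. This is its \emph{monodromy}. It has the properties expected of B-brane transport \cite{HHP,KiS}.

\begin{cor}\label{cor:windows}
\begin{enumerate}
\item[(i)] Varying $\phi$ at a large radius limit preserves the diagram $\cO(m)$, $m\in\Z^n$. So the loop which increases $\phi$ by $m_0\in\Z^n$ acts by $-\otimes\cO(-m_0)$.
\item[(ii)] Suppose that $\nu$ lies on a wall, so that the relations supported on its cells are the multiples of one $b\in\Z^n$. Put $\eta=\frac12\sum|b_i|$. Consider a path $(r_{c,\nu},\phi)$ in $\widehat\cU$ with $\phi$ fixed, joining the two adjacent phases. Its transport preserves the diagram of those $\cO(m)$ with $|b\cdot(m-\phi)|<\eta/2$.
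\end{enumerate}
\end{cor}

\begin{proof}
In (i) we have $\sigma(m)=0$. In (ii), subtracting $\frac{b\cdot(m-\phi)}{2\eta}\operatorname{sgn}(b)$ from $m-\phi$ gives a vector orthogonal to $b$. On each cell this vector agrees with an element of $V$. Hence $\sigma(m)\le|b\cdot(m-\phi)|/2\eta$. Along the path $r(\xi)$ changes by multiples of $b$, which gives equicontinuity. In both cases Proposition \ref{prop:grade} applies.
\end{proof}

The property in (ii) is the one that defines the window equivalences. By (i), the loops coming from rescaling $y$ act trivially on $D^b(Y)$. So the monodromy descends to the parameter space of \cite{KiS}, which is the quotient of $\cU$ by these rescalings.

Now fix $\mu\in\R^n$ and a maximal cell $\tau$ of $\mu$. The $a_i$ with $i\in\tau$ form a configuration in their own right. If the triangulation of a phase $Y$ refines the cells of $\mu$, it restricts to a phase $Y_\tau$ of this configuration, and there is an open embedding $j_\tau:Y_\tau\to Y$. These open substacks cover $Y$.

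\begin{prop}\label{prop:local}
Consider a loop in $\widehat\cU$, based at such a phase $Y$, which consists of points $(r_{c,\mu},\phi)$ and their limits. Let $\Psi$ be its monodromy, and let $\Psi_\tau$ be the monodromy of its restriction to $\Delta_\tau$. Then there are linear isomorphisms
\[\Psi j_{\tau*}\cong j_{\tau*}\Psi_\tau,\qquad j_\tau^*\Psi\cong\Psi_\tau j_\tau^*.\]
\end{prop}

\begin{proof}
Let $W_\tau$ be the restriction of $W$ over $\Delta_\tau$. Then $\cC(W_\tau)\subset\cC(W)$. Lemma \ref{lem:wrap} for $W_\tau$ allows every $\cG\in\cC(W)$ as a test object. So $L_W\cF=L_{W_\tau}\cF$ for $W_\tau$-negative $\cF$, and the inclusion commutes with parallel transport. At the base point the inclusion is $j_{\tau*}$, by formula \eqref{eq:B} for $B$. This gives the first isomorphism. The second follows by taking left adjoints.
\end{proof}

\section{Monodromy around the discriminant}\label{sec:PL}

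Fix a component $\nabla_\gamma$, and let $h$ be the rank of $N_\gamma$. Since $\rho(N_\gamma)=\Z$, the lattice $N_\gamma$ has a basis $a_p,a_{j_1},\dots,a_{j_{h-1}}$ on which $\rho=1$. Here $p,j_1,\dots,j_h$ are new indices. Define $a_{j_h}$ by the relation
\[b=e_{j_1}+\dots+e_{j_h}-he_p ,\]
and put $J=\{p,j_1,\dots,j_h\}$. Let $A'=A\sqcup J$ be the enlarged configuration. We mark its data with primes. It has the face $\gamma'=\gamma\sqcup J$, with $N_{\gamma'}=N_J=N_\gamma$. By \eqref{eq:higgs}, $Z_{\gamma'}=Z_\gamma$.

We shall exhibit two meridians of $\nabla_{\gamma'}$, one at a wall and one coming from $\nabla_\gamma$.

\subsection{Recognizing meridians}\label{subsec:recognize}
Let $\tau_0$ be either $J$ or $\gamma$. Let $\mu$ be a height for $A'$ which vanishes on $\tau_0$ and is positive on $\gamma'\setminus\tau_0$. Let $c(s)$, $|s|\le1$, be a holomorphic disc of coefficients for $A'$. We assume that, among the nonempty cells $\tau$ of $\mu$, the function $f_{c(s),\tau}$ has a critical point only when $\tau=\tau_0$ and $s=0$. We also assume that it then has a single node, at which $\partial_sf\ne0$.

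A \emph{critical sequence} on a face $\beta$ of $A'$ consists of numbers $\lambda_k\to\infty$, coefficients $c_k$ converging to a point $c(s)$ of the disc, and critical points $y_k$ of $f_{c_ke^{-\lambda_k\mu},\beta}$. We scale $y_k$ so that the critical vectors $z^k$ satisfy $\sum_i|z_i^k|=1$.

\begin{lemma}\label{lem:meridian}
\begin{enumerate}
\item[(i)] Every critical sequence has $\beta\supset\gamma'$ and $s=0$. Along a subsequence, $y_k|_{N_\gamma}$ converges to a point over the node, and $z^k_i\to0$ for $i\notin\tau_0$.
\item[(ii)] If no face $\beta\supsetneq\gamma'$ carries a critical sequence, then the loop in $\widehat{\cU'}$ given by $r_{c(s),\mu}$ and the arguments of $c(s)$, for $|s|=1$, is freely homotopic to a meridian of $\nabla_{\gamma'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|z^k|=r_{c_ke^{-\lambda_k\mu}}(\xi_k)$, where $\xi_k=\sum|z^k_i|a_i$. Pass to a subsequence along which $\xi_k$ and the arguments of $y_k$ converge. By Lemma \ref{lem:degen}(ii), $z^k$ converges to a critical vector of $f_{c(s),\tau}$ for some cell $\tau$. So $\tau=\tau_0$ and $s=0$. Since $\tau_0$ generates $N_\gamma$, the points $y_k|_{N_\gamma}$ converge, and the face $\beta\supset\tau_0$ contains $\gamma'$. This proves (i).

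For (ii), let $\lambda$ be large. The disc $c(s)e^{-\lambda\mu}$ misses $\nabla_\beta$ for all $\beta\neq\gamma'$, as otherwise we would obtain a critical sequence on $\beta$. By (i), near this disc the function $f_{\gamma'}$ can have critical points only near the node, and only for small $s$. There it is a small perturbation of $f_{\tau_0}$. After division by a monomial it has a unique critical point near the node, which is nondegenerate. So $\nabla_{\gamma'}$ is locally the zero set of the critical value. This value has exactly one zero on the disc, which is simple, because this is so in the limit $\lambda=\infty$. The boundary of the disc is therefore a meridian, and letting $\lambda\to\infty$ gives the homotopy.
\end{proof}

\subsection{The model wall}

\begin{prop}\label{prop:wall}
There is a phase $Y_+$ of $A'$ and a meridian of $\nabla_{\gamma'}$ whose monodromy is the twist by an $R'$-linear spherical functor $F_0:\sD(Z_\gamma)\to\sD(Y_+)$. There is an exact triangle
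\begin{equation}\label{eq:cotwist}
\id\longrightarrow F_0^RF_0\longrightarrow-\otimes\cO\big(\textstyle\sum_{j\in J}e_j\big)[-h].
\end{equation}
\end{prop}

\begin{proof}
Choose a height $\nu$ which vanishes on $J$, is positive on $\gamma$, and on $\gamma^c$ lies in the minimal chamber. We take the $\nu_i$, $i\notin J$, linearly independent over $\mathbb Q$. Then every relation supported on a cell is a multiple of $b$. Put $c_p=-t$, and $c_i=1$ for $i\neq p$. Only the cell $J$ can carry a critical point. In suitable coordinates,
\[f_{c,J}/y^{a_p}=y_1+\dots+y_{h-1}+(y_1\cdots y_{h-1})^{-1}-t .\]
Its zero set is singular exactly when $t^h=h^h$, and has a single node at $t=h$. So a small disc around $t=h$ satisfies the assumptions of \ref{subsec:recognize}, with $\tau_0=J$ and $\mu=\nu$.

\smallskip\noindent\textit{Step 1. The loop around $t=h$ is a meridian.}
Suppose that $\beta\supsetneq\gamma'$ carries a critical sequence. Then $\sum_{j\in\beta\setminus\gamma'}z_j^k\bar a_j=0$. Write
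\[\max_{j\in\beta\setminus\gamma'}|z^k_j|=e^{-\lambda_ks_k},\qquad s_k\ge0.\]
Along a subsequence, the vectors $(e^{\lambda_ks_k}z^k_j)_{j\in\beta\setminus\gamma'}$ converge to a nonzero relation among the $\bar a_j$. Let $K$ be its support.

Since $y_k|_{N_\gamma}$ converges, we have $\log|y_k|=\lambda_ku^k+O(1)$ with $u^k\in\gamma^\perp$. Thus
\[u^k_j\le\nu_j-s_k+O(1/\lambda_k)\qquad(j\in\beta\setminus\gamma'),\]
with equality up to $O(1/\lambda_k)$ on $K$. Adding to $u^k$ a vector which vanishes on $\beta$ and is very negative elsewhere, we get the inequality for all $j\in\gamma^c$. Hence $K$ lies in a cell of the Higgs problem for a height of the form $\nu+O(1/\lambda_k)-s_k(1,\dots,1)$. For large $k$ this height lies in the minimal chamber, because the closure of that chamber contains $(-1,\dots,-1)$. So $K$ is linearly independent, a contradiction. Lemma \ref{lem:meridian}(ii) now applies.

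\smallskip\noindent\textit{Step 2. The functor.}
As $|t|\to\infty$ and $|t|\to0$, the maps $r_{c,\nu}$ tend to the large radius limits of the phases $Y_+$ and $Y_-$ with
\[U_+=U_\nu\setminus\{x_{j_1}=\dots=x_{j_h}=0\},\qquad U_-=U_\nu\setminus\{x_p=0\}.\]
A cell containing $p$ contains $J$. The cells containing $J$ are the unions of $J$ with the cells of the Higgs problem. So the divisor $\iota:\{x_p=0\}\to Y_+$ is a $\mathbb P^{h-1}$-bundle $\pi$ over $Z_\gamma$, and $\cO(m)$ has degree $b\cdot m$ on its fibers.

Put $F_0=\iota_*\pi^*$, as in \cite{Ho2}. This functor and its adjoints preserve perfect complexes. The triangle \eqref{eq:cotwist} follows from the triangle $\id\to\iota^!\iota_*\to-\otimes\cO(e_p)[-1]$ and the formula $\pi_*\cO(e_p)=\cO(\sum_Je_j)[1-h]$.

\smallskip\noindent\textit{Step 3. The monodromy.}
This is the usual window computation \cite{Se,HLSh}. Let $\Psi$ be the monodromy of the meridian. The inverse loop runs from $t=\infty$ to $t=0$ with $\phi_p=-\frac12+\frac1{4h}$, and returns with $\phi_p=-\frac12-\frac1{4h}$. By Corollary \ref{cor:windows}, the first half preserves the line bundles indexed by
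\[\cW=\{m:0\le b\cdot m\le h-1\},\]
and the second preserves those with $1\le b\cdot m\le h$.

For $m\in\cW$, put $m'=m-e_p$ if $b\cdot m=0$, and $m'=m$ otherwise. On $Y_-$ the inclusion $\cO(m')\to\cO(m)$ is an isomorphism. Hence $\Psi^{-1}$ takes the equivariant diagram $\cO(m)$, $m\in\cW$, to its subdiagram $\cO(m')$. The functor $\mathrm{fib}(\id\to F_0F_0^L)$ does the same. Indeed, $F_0^L\cO(m)=0$ for $1\le b\cdot m\le h-1$, while $F_0F_0^L\cO(m)=\iota_*\iota^*\cO(m)$ for $b\cdot m=0$.

By Beilinson's theorem, the $\cO(m)$ with $m\in\cW$ form a tilting family on the complement of $\{x_{j_1}=\dots=x_{j_h}=0\}$ in affine space. Since $U_+$ is open in this complement, $\sD(Y_+)$ is a localization of the category of presheaves on $\cW$. A linear functor on $\sD(Y_+)$ is therefore determined by its equivariant diagram on $\cW$. So $\Psi^{-1}$ is left adjoint to $T_{F_0}$, and $\Psi\cong T_{F_0}$. Together with \eqref{eq:cotwist}, this shows that $F_0$ is spherical.
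\end{proof}

\subsection{The Aspinwall--Plesser--Wang conjecture}
By \ref{subsec:phases} and \ref{subsec:mf}, the next statement implies Theorem \ref{thm:introA}.

\begin{thm}\label{thm:main}
Let $\Psi$ be the monodromy of a meridian of $\nabla_\gamma$, based at a phase $Y$. There is a linear spherical functor $F:\sD(Z_\gamma)\to\sD(Y)$ such that $\Psi\cong T_F$ as linear functors.
\end{thm}

\begin{proof}
We may assume that the meridian bounds a small disc $c(s)$ through a general point of $\nabla_\gamma$. Extend all coefficients to $A'$ by $c_j=1$ for $j\in J$. Let $\mu$ vanish on $A$, and take its entries on $J$ positive and linearly independent over $\mathbb Q$. Then $A$ is a maximal cell of $\mu$, and every relation supported on a cell vanishes on $J$. So only faces of $A$ can carry critical points. Hence our based loop extends to a loop $(r_{c,\mu},\phi)$ in $\widehat{\cU'}$. It is based at a phase $Y'$ with an open embedding $j:Y\to Y'$. Let $\Psi'$ be its monodromy.

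\smallskip\noindent\textit{Step 1. The extended loop is a meridian of $\nabla_{\gamma'}$.}
We apply Lemma \ref{lem:meridian} with $\tau_0=\gamma$. Suppose that $\beta\supsetneq\gamma'$ carries a critical sequence. Since $z^k_j\to0$ for $j\in J$, we can write
\[\sum_{j\in J}z_j^ka_j=\sum_{i\in\gamma}\zeta_i^ka_i,\qquad \zeta^k_i\to0 .\]
For $i\in\gamma$, add $\zeta^k_i/y_k^{a_i}$ to the $i$-th coefficient. Then $y_k$ becomes a critical point on the face $\beta\setminus J$ of $A$. The corrections tend to zero, because $y_k|_{N_\gamma}$ converges. So $c(0)\in\nabla_{\beta\setminus J}$, contrary to the choice of a general point of $\nabla_\gamma$.

Since $\nabla_{\gamma'}$ is irreducible, the extended loop is conjugate to the loop of Proposition \ref{prop:wall}. So $\Psi'\cong T_{F'}$, where $F'=\Theta F_0$ for some parallel transport $\Theta:\sD(Y_+)\to\sD(Y')$. The monomial $x^\one\in R'$ vanishes on $Z_\gamma$. By linearity, all objects in the image of $F'$ vanish on the open torus of $Y'$.

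\smallskip\noindent\textit{Step 2. The functor $F'$ is supported in $Y$.}
Let $\tau\ne A$ be a maximal cell of $\mu$, defined by $u\le\mu$. Then $\tau\cap A$ is empty or a face of $A$. It does not contain $\gamma$, for otherwise $u$ would vanish on $J$ and $\tau$ would be contained in $A$. So the whole disc $c(s)$ is nondegenerate for the configuration $\tau$, and the restriction of our loop to $\Delta_\tau$ is null-homotopic. Proposition \ref{prop:local} gives $j_\tau^*T_{F'}\cong j_\tau^*$.

For a line bundle $E$ on $Y'$, consider the composite
\[j_\tau^*E\longrightarrow j_\tau^*T_{F'}E\cong j_\tau^*E .\]
It is a torus-invariant endomorphism, hence a scalar. It is invertible on the open torus, hence everywhere. So $j_\tau^*F'F'^R$ kills all line bundles, and is zero. As $F'$ is a retract of $F'F'^RF'$, we get $j_\tau^*F'=0$.

Thus the image of $F'$ is supported on $Y'\setminus\bigcup_{\tau\ne A}Y'_\tau$, a closed subset of $Y'$ contained in $Y$. Put $F=j^*F'$, so that $F'=j_*F$. Both adjoints of $F'$ kill the objects supported on $Y'\setminus Y$. They therefore factor through $j^*$, and give adjoints of $F$ which preserve perfect complexes. Moreover, by Proposition \ref{prop:local},
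\[F^RF\cong F_0^RF_0,\qquad T_F\cong j^*T_{F'}j_*\cong\Psi .\]
So $F$ is spherical with twist $\Psi$. At this point everything is linear over $R'$, which is a subring of $R$ containing $R_\gamma$.

\smallskip\noindent\textit{Step 3. Linearity over $R$.}
By \cite{BFN}, $F$ is given by an equivariant kernel $\mathcal K$ on $Z_\gamma\times_{R_\gamma}Y$. Its endomorphisms form an $M$-graded dg algebra over $R$,
\[\mathcal E=\bigoplus_{m\in M}\Hom(F,F(m))=\bigoplus_{m\in M}\Hom(\id,F^RF(m)).\]
The torus $N_\gamma\otimes\Gm$ acts trivially in \eqref{eq:higgs}, so $\sD(Z_\gamma)$ splits according to its characters. By \eqref{eq:cotwist}, $\mathcal E$ is acyclic in degree $m$ unless $m|_\gamma$ is $0$ or $-\one|_\gamma$. In particular it is acyclic in all degrees $m\ge0$ with $m|_\gamma\ne0$.

These are the degrees of the kernel of $R\to R_\gamma$. So $R_\gamma$ has a semifree resolution as an associative dg $R$-algebra whose generators all lie in such degrees. We can map the generators to $\mathcal E$ one at a time, without obstruction, and obtain a map of $R$-algebras $R_\gamma\to\mathcal E$. This makes $\mathcal K$ a sheaf on
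\[(Z_\gamma\times_{R_\gamma}Y)\times_R\Spec R_\gamma=Z_\gamma\times_RY .\]
Thus $F$ is $R$-linear. By Lemma \ref{lem:rigid}, $T_F\cong\Psi$ as $R$-linear functors.
\end{proof}

\subsection{Complete intersections and Kontsevich's conjecture}\label{subsec:ci}
Let $v_j$, $j\in E_1\sqcup\dots\sqcup E_l$, be vectors which generate a lattice $N_0$ and positively span $N_{0,\R}$. For $K\subset[l]=\{1,\dots,l\}$, put $E_K=\bigcup_{k\in K}E_k$, and let $C^K$ be the cone generated by the $v_j$ with $j\in E_K$. We assume that, for every nonempty proper $K$,
\begin{enumerate}
\item[(N)] $C^K\cap C^{K^c}=0$;
\item[(I)] $C^K$ is not a linear subspace.
\end{enumerate}

Condition (N) holds for a nef-partition \cite{BB}, that is, when the $v_j$ are the rays of a projective toric orbifold and the divisors $L_k=\sum_{j\in E_k}D_j$ are nef. Indeed, the piecewise linear function equal to $1$ on $E_K$ and to $0$ on $E_{K^c}$ is then convex, so it is nonpositive on $C^{K^c}$. Its sum with the complementary function is positive away from the origin. A nef-partition satisfying (I) is called \emph{irreducible}. Both conditions are vacuous for $l=1$.

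Let $\varepsilon_1,\dots,\varepsilon_l$ be the standard basis of $\Z^l$. Consider the configuration in $N_0\oplus\Z^l$ given by
\[a_j=(v_j,\varepsilon_k)\quad(j\in E_k),\qquad a_{p_k}=(0,\varepsilon_k).\]
With $c_{p_k}=-t_k$, its Laurent polynomial is
\[f_c=\sum_k\zeta_k\,(g_k(y)-t_k),\qquad g_k(y)=\sum_{j\in E_k}c_jy^{v_j}.\]
Call $c$ \emph{positive} if all $c_j$ and $t_k$ are positive. We then take $\phi_j=0$ and $\phi_{p_k}=-\frac12$. For positive $c$ put
\[\omega_K=\inf_{y>0}\ \max_{k\in K}\ \log\frac{g_k(y)}{t_k},\qquad \omega=\omega_{[l]},\qquad\omega'=\max_{\emptyset\ne K\subsetneq[l]}\omega_K ,\]
with $\omega'=-\infty$ if $l=1$. The function $\omega$ is finite and convex in $\log|c|$, and $\omega'$ is upper semicontinuous.

The infimum defining $\omega$ is attained. At a minimizer, some nonzero nonnegative combination of the logarithmic gradients of the maximal $g_k/t_k$ vanishes. The gradient of $g_k$ is a strictly positive combination of the $v_j$, $j\in E_k$. So, by (I), every nonzero nonnegative relation among the gradients involves all $k$. It follows that all $g_k/t_k$ are equal at the minimizer, and that any proper subset of the gradients is linearly independent. Hence
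\begin{equation}\label{eq:omega}
\omega'<\omega .
\end{equation}
If $\omega(c)=0$, the minimizer gives a critical point of $f_c$ with all $\zeta_k>0$. So the real hypersurface $\{\omega=0\}$ lies in $\nabla_\Delta$. Therefore $\nabla_\Delta$ is a component, in which $\{\omega=0\}$ is Zariski dense. We call a general point of $\{\omega=0\}$ a \emph{positive real conifold point}.

For $K\subset[l]$ put $m^K=-\sum_{k\in K}e_{p_k}$. The cube of line bundles $\cO(m^K)$ is the Koszul complex of $x_{p_1},\dots,x_{p_l}$.

\begin{lemma}\label{lem:real}
Let $c$ be positive with $\omega'<0$. Then $\sigma(m^K)<1/4$ for all nonempty proper $K$. If also $\omega\neq0$, this holds for all $K$.
\end{lemma}

\begin{proof}
The indicator vector of $E_k\cup\{p_k\}$ lies in $V$. So, modulo $V$, the vector $m^K-\phi$ has entries $s_k/4$ on $E_k$ and $-s_k/4$ at $p_k$, where $s_k=1$ for $k\in K$ and $s_k=-1$ otherwise. Hence $\sigma(m^K)\le1/4$.

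If equality holds, this vector is orthogonal to $V$ for the weights $r=r_c(\xi)$, at some $\xi\in\Delta$. This means that
\[r_{p_k}=\sum_{j\in E_k}r_j\quad\text{for all }k,\qquad \sum_{j\in E_K}r_jv_j=\sum_{j\in E_{K^c}}r_jv_j .\]
Both sides of the second equation vanish by (N). One of $K$ and $K^c$ meets $\{k:r_{p_k}>0\}$ in a nonempty set $K'$. There is $y_1>0$ such that $r_j/r_{p_k}=c_jy_1^{v_j}/t_k$ whenever $j\in E_k$ and $r_j>0$. For every $y>0$, Jensen's inequality gives
\[\sum_{k\in K'}r_{p_k}\log\frac{g_k(y)}{t_k}\ \ge\sum_{j\in E_{K'}}r_j\,\langle\log y-\log y_1,v_j\rangle=0 .\]
So $\omega_{K'}\ge0$, which forces $K'=[l]$. Thus $K$ is $\emptyset$ or $[l]$. No proper face contains all the $p_k$, so all $r_j$ are positive. Then $g_k(y_1)=t_k$ for all $k$, and $\omega=0$.
\end{proof}

A path of positive coefficients may meet other branches of the discriminant. However, $\nabla$ has real codimension two and the condition $\sigma(m^K)<1/4$ is open. We can therefore perturb the path into $\cU$ while keeping this condition. We do so without further comment.

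\begin{lemma}\label{lem:acyclic}
Let $c\in\cU$ be positive with $\omega'<0<\omega$. Then the natural map
\[\colim_{K\ne\emptyset}\cL(m^K)\longrightarrow\cL(0)\]
is an isomorphism.
\end{lemma}

\begin{proof}
Choose positive rational numbers $n_j$ with $\sum n_jv_j=0$ and $\sum n_j\le1$, and put $w_k=\sum_{j\in E_k}n_jv_j$. Then $\sum w_k=0$. By (I), as above, any proper subset of the $w_k$ is linearly independent. Add the vector $w_k$ to the family indexed by $E_k$, and replace $M$ by a sublattice of finite index on which the new vectors are integral. This changes neither $\Delta$ nor the cones $C^K$, so \eqref{eq:omega} and Lemma \ref{lem:real} remain valid. As the new coefficients tend to zero, we recover the original $W$ and $\psi_m$, and hence the original objects $\cL(m^K)$. For small positive values of the new coefficients we still have $\omega'<0<\omega$.

The open set $\mathcal B=\{\omega'<0<\omega\}$ of positive coefficients is connected. Indeed, scaling all $t_k$ by $e^s$ lowers both functions by $s$. So by \eqref{eq:omega}, each orbit of this scaling meets $\mathcal B$ in a nonempty interval.

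Let $\nu$ be a small generic perturbation of the height which is $0$ on the $p_k$, is $-1$ on the new indices, and is a large constant on the remaining ones. Along the positive ray $|c|=e^{-\lambda\nu}$ we eventually have $\omega>0$, since $\sum w_k=0$. We also have $\omega'<0$. To see this, for proper $K$ choose $u$ with $\langle u,w_k\rangle=-2$ for $k\in K$, and evaluate at $y=e^{\lambda u}$. So the ray lies in $\mathcal B$ for large $\lambda$.

No cell of $\nu$ contains all the $p_k$, again since $\sum w_k=0$. Hence the Koszul complex is exact on the phase of $\nu$, and the assertion holds at its large radius limit. By Lemma \ref{lem:real} and Proposition \ref{prop:grade}, we can transport the cube from there to $c$ along a path in $\mathcal B$.
\end{proof}

Let $Y$ be a phase in which $\{p_1,\dots,p_l\}$ is a cell, and let $P\subset Y$ be the substack $\{x_{p_1}=\dots=x_{p_l}=0\}$. The positive rays leading to its large radius limit eventually lie in the logarithmically convex region $\{\omega<0\}$. Let $c^0$ be a positive real conifold point. The disc $t_k=t\,t_k^0$, $|t-1|\le\delta$, is transverse to $\nabla_\Delta$, since $\partial_tf=-\sum\zeta_kt^0_k\ne0$ at the node. Join the large radius limit to the point $t=1+\delta$ inside $\{\omega<0\}$. This defines the \emph{conifold meridian}.

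\begin{thm}\label{thm:conifold}
The monodromy of the conifold meridian is the twist by $\cO_P$, as a linear autoequivalence of $\sD(Y)$.
\end{thm}

\begin{proof}
Let $\cL_\pm$ be the diagrams at $t=1\pm\delta$. Let $\Phi_\uparrow$ and $\Phi_\downarrow$ be the transports from $1+\delta$ to $1-\delta$ along the upper and lower semicircles. For small $\delta$, Lemma \ref{lem:real} shows that $\sigma(m^K)<1/4$ on the whole circle if $K$ is nonempty and proper, and at its two real points for all $K$.

On the open upper semicircle the entries of $m^\emptyset-\phi$ lie in $[0,\frac12)$. On the open lower one the entries of $m^{[l]}-\phi$ lie in $(-\frac12,0]$. Subtracting a multiple of $\one$ gives $\sigma<1/4$ in both cases. By Proposition \ref{prop:grade} and Lemma \ref{lem:acyclic},
\[\Phi_\uparrow\cL_+(0)\cong\cL_-(0)\cong\colim_{K\neq\emptyset}\cL_-(m^K)\cong\Phi_\downarrow\Big(\colim_{K\neq\emptyset}\cL_+(m^K)\Big).\]
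The path in $\{\omega<0\}$ identifies the cube $\cL_+(m^K)$ with the Koszul complex on $Y$. So the inverse of the monodromy $\Psi$ takes $\cO_Y$ to the ideal sheaf $\mathcal I_P$.

Here $Z_\Delta$ is a point. So Theorem \ref{thm:main} says that $\Psi$ is the twist by an object $\mathcal S$, which vanishes on the open torus. We obtain an equivariant exact triangle
\[\mathcal I_P\longrightarrow\cO_Y\longrightarrow R\Gamma(Y,\mathcal S)^\vee\otimes\mathcal S .\]
The first map is torus-invariant and is invertible on the open torus, so it is a nonzero multiple of the inclusion. Thus the third term is $\cO_P$. As $\cO_P$ is indecomposable, $\mathcal S\cong\cO_P$ up to a shift and a character of $\T$. Neither affects the twist. By Lemma \ref{lem:rigid}, the resulting isomorphism $\Psi\cong T_{\cO_P}$ can be taken to be linear, for the evident linear structure on the functor $\sD(\mathrm{pt})\to\sD(P)\to\sD(Y)$.
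\end{proof}

Now take an irreducible nef-partition on a projective toric orbifold $P$. The total space $Y$ of $\bigoplus\cO(-L_k)$ is a phase as above, with zero section $P$. Let $X\subset P$ be the complete intersection of sections $s_k$ of $\cO(L_k)$, and put $w=\sum x_{p_k}s_k$, graded by scaling the fibers.

By \cite{Is,Hi}, pullback to $Y|_X$ followed by pushforward is an equivalence $D^b(X)\cong\MF(Y,w)$. The sheaves $\cO_{Y|_X}$ and $\cO_P$ are represented by the same Koszul factorization, up to a shift and a line bundle. We normalize the equivalence by this shift and line bundle, so that $\cO_X$ corresponds to $\cO_P$.

\begin{cor}\label{cor:kontsevich}
The conifold meridian acts on $D^b(X)$ by $T_{\cO_X}$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:conifold} and \ref{subsec:mf}, it acts by the twist of the functor $\MF(\mathrm{pt},0)=D^b(\mathrm{pt})\to\MF(Y,w)$ which takes $\C$ to $\cO_P$.
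\end{proof}

\subsection{Example: punctured Riemann surfaces}
Let $A$ consist of all lattice points of a lattice polygon. For $c\in\cU$, the curve $\{f_c=0\}\subset(\C^*)^2$ is a punctured Riemann surface. Its genus is the number of interior lattice points, and its punctures correspond to the primitive boundary segments. The phases are toric Calabi--Yau threefolds, and the Landau--Ginzburg mirror of the surface has potential $w=x^\one$. There are two kinds of components.

\subsubsection{Collision of punctures}
Every edge $\gamma$ of lattice length at least two gives a component, along which two punctures collide. The polygon contains a point at lattice distance one from the edge, and a minimal chamber selects such a point. Hence $Z_\gamma=\mathbb A^1$. By Theorem \ref{thm:main}, the exchange of two punctures acts by the twist of a spherical functor $D^b(\mathbb A^1)\to D^b(Y)$.

\subsubsection{Nodes}
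Along the principal component the surface acquires a node, and every meridian acts by the twist of a single spherical object. Each interior lattice point $a_p$ puts $A$ in the form of \ref{subsec:ci} with $l=1$. Its conifold point is where the real oval $\{g_1=t_1\}$ in the positive quadrant shrinks to a point. By Theorem \ref{thm:conifold}, the corresponding spherical object is $\cO_{D_p}$, in every phase which contains the compact divisor $D_p$.

\smallskip
When the polygon is a triangle, one of the phases is an orbifold $[\C^3/\hat G]$ of the kind studied in \cite{HJL}. Its twisted sectors are lines or points, and they correspond to the lattice points in the interior of an edge and of the triangle respectively. These two shapes are exactly the two Higgs phases found above.

\appendix

\section{Admissibility of $W_{r,\phi}$}\label{app:adm}

We prove Lemma \ref{lem:adm}. Admissibility is preserved under uniform limits, so we may assume that $r=r_c$ and $|v|\ge\frac32\kappa$ on $S$. Write $\chi_j=\ee(\theta_j+\phi_j)$. For any smooth real homogeneous functions $r'_j(\xi)$, put $W'=\sum r'_j\chi_j$ and $v'=\sum r'_j\chi_ja_j$. Then $\partial_\theta W'=2\pi\ii v'$, and
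\begin{equation}\label{eq:bracket}
\tfrac1{2\pi}\im(\overline{\partial_\xi W'}\cdot\partial_\theta W')=\re\sum_j\bar\chi_j\,dr'_j(v').
\end{equation}

Take $r'=r$ at an interior point of $\Delta$. By \eqref{eq:dr}, the right hand side equals
\[\bar v(Q^{-1}v)=\sum_jr_j\,|a_j(Q^{-1}v)|^2 .\]
This is at least $|v|^2\ge\frac94\kappa^2$, because $\|Q\|\le1$. It is at most $1$, because it is the squared norm of the projection of $(\chi_j)$ to $V_\C$, for the weights $r$. In particular
\begin{equation}\label{eq:small}
|dr_j(v)|=r_j\,|a_j(Q^{-1}v)|\le\sqrt{r_j}.
\end{equation}

It remains to smooth $r$ along the boundary of $C$. Choose a smooth function $\beta$ with $\beta(x)=0$ for $x\le\epsilon$, $\beta(x)=x$ for $x\ge3\epsilon$, and $0\le\beta'\le2$. Choose an interior point $\xi_0\in\Delta$, and put
\[r'_j(\xi)=\rho(\xi)\,\beta\big(r_j(\xi')/\rho(\xi)\big),\qquad \xi'=\xi+\epsilon^2\rho(\xi)\xi_0 .\]
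These functions are smooth on a conic neighborhood of $C\setminus0$, and we cut them off away from $C$. Then $W'\to W$ uniformly as $\epsilon\to0$, and condition (i) of Definition \ref{def:adm} is clear.

If $\xi$ lies on a facet not containing $a_j$, then $r_j(\xi)=0$. By Lemma \ref{lem:degen}(i), $r'_j(\xi)=0$ for small $\epsilon$. This gives (ii).

The same lemma shows that on $S$
\[v'=v(\theta,\xi')+O(\epsilon),\qquad dr'_j=\beta'(r_j(\xi'))\,dr_j(\xi')+O(\epsilon).\]
Where $\beta'\ne1$ we have $r_j(\xi')\le3\epsilon$, so \eqref{eq:small} applies to show that $dr_j(v)=O(\sqrt\epsilon)$ at $(\theta,\xi')$. Hence \eqref{eq:bracket} is at least $\frac94\kappa^2-O(\sqrt\epsilon)$, which gives (iii). \qed

\section{The category at a large radius limit}\label{app:ccc}

We prove Proposition \ref{prop:ccc}. Write $\vartheta_i=\theta_i+\phi_i$, and let $I,J$ denote cells of the generic height $\nu$. Put
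\[\Lambda=\bigcup_I\{\vartheta_i\in\Z\text{ for }i\in I\}\times C_I\subset T^*V .\]

\smallskip\noindent\textit{Step 1. $\cC(W)$ consists of the sheaves with microsupport in $\Lambda$.}
One inclusion holds because $W=\rho$ on $\Lambda$. Conversely, suppose that the microsupport of some $\cF\in\cC(W)$ has a point outside $\Lambda$. Choose one with $\xi$ in the relative interior of $C_I$, with $|I|$ as large as possible. Near any such point the microsupport is contained in $V\times C_I$. There we have $W=\sum_{i\in I}z_i$, where $z_i=\xi_i\ee(\vartheta_i)$ and the $\xi_i$ are linear coordinates.

By involutivity \cite[Proposition 6.5.2, Theorem 6.5.4]{KS}, the microsupport contains the trajectory of the Hamiltonian $\im\sum_Iz_i$ through our point. Along it $\dot z_i=-2\pi|z_i|$, so it stays in the relative interior of $C_I$ and outside $\Lambda$. Those $z_i$ which lie in $\R_{>0}$ tend to $0$. There is at least one other, and its real part tends to $-\infty$. This contradicts $W>0$.

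\smallskip\noindent\textit{Step 2. The functor.}
An object $E\in\sD(Y)$ gives a diagram $E_m=\Hom(\cO(-m),E)$ on $\Z^n$, that is, a sheaf on $\Z^n$ for the topology of upward closed sets. Following Bondal \cite{Bo}, let $BE$ be its pullback under $\theta\mapsto-\lfloor\vartheta\rfloor$, so that
\begin{equation}\label{eq:B}
(BE)_\theta=E_{-\lfloor\vartheta\rfloor}.
\end{equation}
This map is equivariant for $M$ and continuous for the topology in (S2), so $B$ is linear.

Let $E_{I,m}$ be the pushforward of $\cO(m)$ from the affine chart of $I$. Then $BE_{I,m}$ is the constant sheaf on
\[O_{I,m}=\{\vartheta_i<m_i+1\text{ for }i\in I\},\]
whose microsupport lies in $\Lambda$. The $E_{I,m}$ generate $\sD(Y)$, so $B$ takes values in $\cC(W)$.

We have $\cO(m)=\lim_IE_{I,m}$. The empty cell can be omitted from this limit, since $\Delta$ is contractible. The closed cover of $\Delta$ by the $\Delta_I$ likewise gives $\tr_{1/4}\cP_{\psi_m}=\lim_I\C_{O_{I,m}}$. Hence, as equivariant diagrams,
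\[B\cO(m)=\tr_{1/4}\cP_{\psi_m}=L_W\cP_{\psi_m}=\cL(m).\]

\smallskip\noindent\textit{Step 3. Full faithfulness.}
By \v Cech resolutions it is enough to treat $\Hom(E_{I,m},E)$, where $E$ is pushed forward from the chart of a cell $J$. Then $BE$ has microsupport in $V\times C_J$. Since $C_I\cap C_J=C_{I\cap J}$, we have $O_{I,m}-C_J^\vee=O_{I\cap J,m}$. So by (S2) we may replace $I$ by $I\cap J$ on both sides.

The object $E_{I\cap J,m}$ is a colimit of objects $E_{J,m'}$, so we may further assume that $I=J$. By (S2) again, the sections of $BE$ over $O_{J,m}$ are its sections over $\{m_j<\vartheta_j<m_j+1,\ j\in J\}$. They equal $E_{-m}=\Hom(E_{J,m},E)$, as required.

\smallskip\noindent\textit{Step 4. Generation.}
Let $\cG\in\cC(W)$ be right orthogonal to all $\C_{O_{I,m}}$. Take a point $\theta^0$ with all $\vartheta^0_i\notin\Z$. Translate the cone $\theta^0-\operatorname{int}C_I^\vee$ linearly to $O_{I,\lfloor\vartheta^0\rfloor}$. This motion is positive on the microsupport of its constant sheaf, which misses $\Lambda\setminus0$ until the last moment. By Lemma \ref{lem:gks}, $\cG$ has no sections over $\theta^0-\operatorname{int}C^\vee_I$.

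The constant sheaf on $\theta^0-\operatorname{int}C^\vee$ is $\cP_{\theta^0}$. As in Step 2, it is the finite limit of the constant sheaves on these cones. So $\cG$ has no sections over $\theta^0-\operatorname{int}C^\vee$. Such sets form a basis of neighborhoods for the topology in (S2), and hence $\cG=0$. Thus $B$ is an equivalence. \qed

\end{document}
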